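\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathfrak k}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}
\title{Static black holes with no continuous spatial symmetry:\\
vortex lattices for the Einstein--Yang--Mills--Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study gravity weakly coupled to a gauge theory broken to $U(1)$, such as
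the Georgi--Glashow or the Weinberg--Salam model. For every magnetic charge
$k\ge3$ we prove that there are static, asymptotically flat black holes, with
a regular nondegenerate horizon, whose only Killing field is the time
translation. They are surrounded by a lattice of $2k-2$ vortices, which may
form a regular polygon or, for suitable $k$, any Platonic solid. Black holes
of this kind were predicted by Ridgway and Weinberg in 1995 from a formal
expansion. The proof is a Lyapunov--Schmidt reduction at zero gravitational
coupling.
\end{abstract}

\section{Introduction}

Israel's theorems \cite{I} say that a static, asymptotically flat black hole
with a connected nondegenerate horizon is spherically symmetric, in vacuum or
in the presence of a Maxwell field. It is natural to ask how much of this
symmetry survives with other matter fields (see the review \cite{CCH}). In
this paper we prove that no continuous part of it need survive, even when the
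matter is the bosonic sector of the electroweak theory.

\head{The Einstein--Yang--Mills--Higgs model.}
Let $\mathsf K$ be a compact Lie group with an invariant inner product on its
Lie algebra $\kk$. Let $\mathsf K$ act orthogonally on $\R^d$, and let $V\ge0$
be an invariant polynomial vanishing at $\Phi_0\in\R^d$. The unknowns are a
metric, a connection $A$ with curvature $F$, and a Higgs field $\Phi$. With
Newton constant $G$ and matter Lagrangian
$\frac14F_{ab}\cdot F^{ab}+\frac12D_a\Phi\cdot D^a\Phi+V(\Phi)$, the equations
are
\begin{gather}
\Ric=8\pi G\,S,\qquad
S_{ab}=F_{ac}\cdot F_b{}^c-\tfrac14g_{ab}F_{cd}\cdot F^{cd}
+D_a\Phi\cdot D_b\Phi+Vg_{ab},\label{E}\\
\EE:=\big(d_A^*F+\mu(\Phi,D\Phi),\ d_A^*D\Phi+\nabla V(\Phi)\big)=0.\label{M}
\end{gather}
Here $\mu(\Phi,\Psi)\in\kk$ is defined by
$\mu(\Phi,\Psi)\cdot\xi=\Psi\cdot\xi\Phi$. We make three assumptions.
\begin{itemize}
\item[(H1)] The stabilizer of $\Phi_0$ has Lie algebra $\R Q$, with
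$\exp(2\pi Q)=1$. The Hessian $V''(\Phi_0)$ is positive definite on
$(\kk\Phi_0)^\perp$.
\item[(H2)] $\kk=\kk_0\oplus\kk_1$, where $[Q,\kk_0]=0$ and $\kk_1\simeq\C$ is
a plane on which $\operatorname{ad}Q$ is multiplication by $i$.
\item[(H3)] There is an isometric involution $C$ of $\kk\oplus\R^d$,
preserving each summand, the bracket, the action and $V$, with
$C\Phi_0=\Phi_0$ and $CQ=-Q$.
\end{itemize}
Thus $Q$ is the electric charge, $\kk_1$ carries the $W$ boson, and $C$ is
charge conjugation. We use the $W$ mass as unit, so that $|\xi\Phi_0|=|\xi|$
for $\xi\in\kk_1$.

There are two standard examples, both with $V=\lambda(|\Phi|^2-v^2)^2$ and
$\lambda,v>0$. In the Georgi--Glashow model $SO(3)$ acts on $\R^3$; here $C$
acts on $\kk$ as a half-turn about an axis orthogonal to $\Phi_0$, and on
$\R^3$ as minus this half-turn. In the Weinberg--Salam model $U(2)$ acts on
$\C^2$, with arbitrary gauge couplings; here $\Phi_0=(0,v)$,
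$Q=\operatorname{diag}(i,0)$, and $C$ is complex conjugation.

\head{Results.}
Fix an integer $k\ge3$. We show that for every sufficiently small $G>0$ the
equations \eqref{E}--\eqref{M} have a one-parameter family of static,
asymptotically flat black hole solutions of magnetic charge $k$, analytic
across the horizon, for which {\it every Killing field of the exterior is a
constant multiple of $\partial_t$}. (See Theorem~\ref{main}.)

The $W$ field of these solutions has, to leading order, $2k-2$ vortices on
each sphere around the horizon. For every $k\ge3$ they may be placed at the
vertices of a regular polygon on a great circle. For $k=3,4,5,7,11$ they may
instead form a tetrahedron, octahedron, cube, icosahedron or dodecahedron,
respectively. The lattice is visible in the metric itself: to leading order
the scalar curvature is a positive multiple of $|W|^2$.

\head{Physical background.}
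Lee, Nair and Weinberg \cite{LNW} found that a small magnetic
Reissner--Nordstr\"om black hole is unstable to the condensation of charged
vector bosons. Ridgway and Weinberg \cite{RW} identified the unstable modes
for general charge. They expanded formally about the onset of the instability
and were led to static black holes without rotational symmetry. Theirs is the
closest earlier work, and the radial problem \eqref{radial} and the multiplet
$\HH$ below come from these papers. Maldacena \cite{Ma} argued that magnetic
black holes in the Standard Model carry a corona of the electroweak vortices
of Ambj\o rn and Olesen \cite{AO}. Axially symmetric solutions were computed
numerically in \cite{HKK} for the Georgi--Glashow model and in \cite{GV} for
the electroweak theory. There is also numerical evidence for static black
holes without spatial isometries in models with a nonminimally coupled scalar
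\cite{HRSF}.

Rigorous constructions cover other situations. They give spherically symmetric
Einstein--Yang--Mills black holes \cite{SWY}, rotating axisymmetric black holes
with scalar hair \cite{CS}, and electroweak vortex lattices in flat space
\cite{GS}. Black holes without spatial symmetry are known to exist when the
cosmological constant is negative \cite{CDK}, where asymmetric data can be
prescribed at infinity. In our problem the conditions at infinity are
spherically symmetric and the symmetry breaks spontaneously. To our knowledge
the existence of the Ridgway--Weinberg black holes has not been proved before,
for any gauge theory or charge.

\head{Methods.}
We follow the degenerate perturbation scheme which Alama, Berlinsky and
Bronsard \cite{ABB} used for vortex lattices in layered superconductors. They
work on a nontrivial line bundle, switch off a coupling constant, and remove
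the gauge and translation degeneracies. A finite dimensional family of vortex
configurations remains. The coupling is restored by a Lyapunov--Schmidt
reduction, and the lattice is detected at second order.

For us $G$ replaces the Josephson coupling and the bundle lives over the
horizon. The degenerate family consists of its holomorphic sections. The
metric sees the vortices only at second order in their amplitude, and we use
this term to exclude Killing fields. The Einstein action is indefinite, so we
solve the reduced equation by symmetry rather than by minimization, as in the
equivariant branching lemma \cite{GSS}. We also use two standard devices:
passing to a Riemannian metric, as in \cite{CDK}, and the DeTurck gauge in the
form given by Biquard \cite{Bi}.

Section 2 describes the bundles and their symmetries, and Section 3 fixes the
gauge. In Section 4 we state the theorem and analyze the case $G=0$. The
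reduction is carried out in Section 5 and the proof is completed in Section 6.

\section{Formulation of the problem}

\head{Riemannian form.}
Let $\MM=\R^2\times S^2$ carry the Ricci-flat metric
\[
g_0=f\,d\tau^2+f^{-1}dr^2+r^2d\Omega^2,\qquad f=1-\frac2r,\quad r\ge2,\quad
\tau\in\R/8\pi\mathbb Z .
\]
It is analytic in the coordinates $x+iy=(r/2-1)^{1/2}e^{(r+i\tau)/4}$ on
$\R^2$. The group $O(2)$ acts on this factor and fixes the axis $\{r=2\}$. We
put $\Sigma=(2,\infty)\times S^2$. The Laplacian of a radial function is
$\Delta\psi=r^{-2}(r^2f\psi')'$. Hence, for $\eta>0$,
\begin{equation}\label{barriers}
\Delta r^{-3/4}\le-\tfrac3{16}r^{-11/4},\qquad
\Delta e^{-\eta r}\le\eta^2e^{-\eta r},\qquad
\Delta\log r=r^{-2}.
\end{equation}

The homomorphism $e^{i\theta}\mapsto\exp(k\theta Q)$ turns the oriented frame
bundle of $S^2$ into a $\mathsf K$-bundle, which we pull back to $\MM$. The
group $O(2)$ acts trivially on its fibres. The Levi-Civita connection of $S^2$
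induces a connection $A_0$ whose curvature is $-kQ$ times the area form of
$S^2$. This is what we mean by magnetic charge $k$. The section $\Phi_0$ is
parallel, and $(A_0,\Phi_0)$ solves \eqref{M} for every constant multiple of
$g_0$. The bundle with fibre $\kk_1$ is the line bundle
$L=(TS^2)^{\otimes k}$, of degree $2k$.

\begin{lem}\label{wick}
Let $(g,A,\Phi)$ be an analytic, $O(2)$-invariant Riemannian solution of
\eqref{E}--\eqref{M} on $\MM$. Off the axis $g=N^2d\tau^2+\gamma$, with $N$
and $\gamma$ defined on $\Sigma$. The metric $-N^2dt^2+\gamma$, with the same
$A$ and $\Phi$, is a solution on $\R\times\Sigma$. It extends analytically
across a bifurcate Killing horizon of $\partial_t$, with surface gravity
$1/4$.
\end{lem}

\begin{proof}
Invariance under $\tau\mapsto-\tau$ removes the cross terms of $g$ and the
$d\tau$ component of $A$. The equations then reduce to a system on $\Sigma$
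which does not depend on the sign in front of $N^2d\tau^2$.

Near the axis the fields are built from $dx^2+dy^2$, $d\sigma$ and tensors on
$S^2$, with coefficients analytic in $\sigma=x^2+y^2$. The substitution $y=iT$
gives real analytic Lorentzian fields for small $\sigma=x^2-T^2$. They solve
the equations by analytic continuation. In the wedge $x>|T|$ they agree with
the static solution, where $T/x=\tanh(t/4)$. The Killing field is
$\partial_t=\frac14(x\partial_T+T\partial_x)$, and its horizon is $x=\pm T$.
\end{proof}

\head{Vortex configurations.}
By (H3) the homomorphism above extends to orientation reversing frames, a
reflection being sent to $C$. Therefore $O(3)$ acts on all our bundles. It
preserves $g_0$, $A_0$, $\Phi_0$ and the equations, and its elements of
determinant $-1$ act antilinearly on $L$. The constant gauge transformations
$\exp(\theta Q)$ also preserve these data, and they multiply $L$ by
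$e^{i\theta}$.

Let $\HH$ be the space of holomorphic $L$-valued $(1,0)$-forms on $S^2$. These
are the sections of a line bundle of degree $2k-2$. So every effective divisor
of that degree is the zero divisor of some $w\in\HH$, unique up to a complex
factor.

Let $\Gamma\subset O(3)$ be finite and $\Gamma_0=\Gamma\cap SO(3)$. We call
$(\Gamma,Z)$ {\it admissible} if:
\begin{itemize}
\item[(i)] $\Gamma_0$ is not cyclic and $\Gamma\ne\Gamma_0$;
\item[(ii)] $Z$ is a $\Gamma$-invariant effective divisor of degree
$2k-2<|\Gamma_0|$;
\item[(iii)] $Z$ is not supported in a pair of antipodal points.
\end{itemize}
A regular $(2k-2)$-gon on a great circle, with its full symmetry group, is
admissible for every $k\ge3$, since $|\Gamma_0|=4k-4$. The vertex sets of the
five Platonic solids are admissible too. By (i), $\Gamma_0$ fixes no nonzero
vector of $\R^3$.

Fix an admissible pair, and $w\in\HH$ with divisor $Z$. Each element of
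$\Gamma$ multiplies $w$ by a phase, which we cancel by composing with some
$\exp(\theta Q)$. We obtain a group $\hat\Gamma$ of symmetries which covers
$\Gamma$ and fixes $w$.

\begin{lem}\label{fixed}
The subspace of $\HH$ fixed by $\hat\Gamma$ is $\R w$.
\end{lem}

\begin{proof}
The elements covering $\Gamma_0$ act linearly, so they fix a complex subspace.
If its dimension were at least two, there would be infinitely many
$\Gamma_0$-invariant effective divisors of degree $2k-2$. But by (ii) such a
divisor is supported on the finitely many points with nontrivial stabilizer.
So that subspace is $\C w$. The other elements of $\hat\Gamma$ are antilinear
and fix $w$.
\end{proof}

\head{The radial profile.}
Consider
\begin{equation}\label{radial}
-\ell_0^2:=\inf\Big\{\int_2^\infty\Big(fU'^2-\frac k{r^2}U^2\Big)dr:\
\int_2^\infty U^2dr=1\Big\},
\end{equation}
with no condition at $r=2$. This is the ground state problem for the potential
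$-k/r^2$ on the surface $(\R^2,f\,d\tau^2+f^{-1}dr^2)$. The potential tends to
zero at infinity. The infimum is negative, because $f\le1$ and $k$ exceeds the
Hardy constant $1/4$. It is therefore a simple eigenvalue, with a smooth
positive eigenfunction $U_0$. We take $\ell_0>0$. By comparison,
$U_0=O(e^{-\eta r})$ for every $\eta<\ell_0$. We set
\[
W_0=U_0(r)\,w,
\]
an $L$-valued one-form on $\MM$.

\section{Fixing a gauge}

We look for solutions of the form
\[
\hat g=\ell^2g,\quad g=g_0+h,\qquad A=A_0+\alpha,\qquad\Phi=\Phi_0+\varphi,
\]
where $\ell>0$ is a constant. Write $\alpha=aQ+\alpha'$ with $\alpha'\perp Q$.
We call $m=(\alpha',\varphi)$ the {\it massive part}, and denote by $W$ the
$\kk_1$ component of $\alpha'$. The mass matrix is
\[
M(\alpha',\varphi)=\big(\mu(\Phi_0,\alpha'\Phi_0),\
V''(\Phi_0)\varphi+\mu(\Phi_0,\varphi)\Phi_0\big).
\]
It is symmetric, parallel, and positive definite by (H1). It preserves the $W$
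component and is the identity there. Fix $\eta>0$ with $\eta^2<\ell_0^2M$.

\head{Function spaces.}
All sections are taken to be invariant under $O(2)\times\hat\Gamma$. On
$\{r\le5\}$ we use the ordinary $C^{n,1/2}$ norms. On $\{r>4\}$ we measure
them in balls of the covering space in which $\tau\in\R$. The space $C^n_p$ is
defined by the weight $r^p$ and balls of radius $r/10$, rescaled to unit size.
The space $E^n$ is defined by the weight $e^{\eta r}$ and balls of fixed
radius. We take
\[
u=(h,a,m)\in X:=C^2_{3/4}\times C^2_{3/4}\times E^2,\qquad
Y:=C^0_{11/4}\times C^0_{11/4}\times E^0 .
\]
We identify $W_0$ with the element of $X$, or of $Y$, whose other components
vanish.

\head{The modified equations.}
Let $\beta_gh=-\operatorname{div}_gh+\frac12d\operatorname{tr}_gh$, and let
$\delta_g^*$ be the symmetrized covariant derivative. We use the standard
identities \cite{Bi}
\begin{equation}\label{bianchi}
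\begin{gathered}
\beta_g\Ric_g=0,\qquad 2\beta_g\delta_g^*=\nabla^*\nabla-\Ric_g,\\
D\Ric_{g_0}(h)=\tfrac12\Delta_Lh-\delta_{g_0}^*\beta_{g_0}h .
\end{gathered}
\end{equation}
The Lichnerowicz operator $\Delta_L$ of $g_0$ is $\nabla^*\nabla$ plus a
curvature term of order $r^{-3}$.

Let $\DD\xi=(d_A\xi,-\xi\Phi)$ be the infinitesimal gauge action. Its adjoint
for $\hat g$ is $\DD^*(\alpha,\varphi)=d_A^*\alpha-\mu(\Phi,\varphi)$. Gauge
invariance of the matter action gives $\DD^*\EE=0$ identically. Define
\begin{equation}\label{N}
\NN(u,\ell,G)=\Big(\Ric_g+\delta_g^*\beta_{g_0}h-8\pi G\,S,\quad
\ell^2\big[\EE+\DD\DD^*(\alpha,\varphi)\big]\Big),
\end{equation}
where $S$, $\EE$ and $\DD^*$ are computed with $\hat g$. The second entry is
split, like $(\alpha,\varphi)$, into a $Q$ component and a massive part.

If $m=0$, then $D\Phi=0$, and $F$ and $\DD^*(\alpha,\varphi)$ are parallel to
$Q$. Hence
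\begin{equation}\label{trunc}
\text{the massive part of $\NN$ vanishes whenever $m=0$.}
\end{equation}
So every term of the massive part contains $m$ or one of its derivatives, with
a bounded coefficient. In the other two components, the terms containing $m$
decay exponentially. The remaining ones are $O(r^{-11/4})$, since the
curvature of $A_0+aQ$ is $O(r^{-7/4})$. It follows that $\NN$ is a smooth map
into $Y$ from a neighborhood of $(0,\ell_0,0)$ in $X\times\R^2$. Moreover
$\NN(0,\ell,0)=0$.

\begin{thm}\label{gauge}
If $\NN(u,\ell,G)=0$ and $\|u\|_X$ is small enough, then $(\hat g,A,\Phi)$ is
an analytic solution of \eqref{E}--\eqref{M}.
\end{thm}

\begin{proof}
For small $h$ the system $\NN=0$ is elliptic. Its symbol is triangular,
because $S$ contains only first derivatives of the matter fields. Schauder
estimates, applied alternately to the two entries of \eqref{N}, give
smoothness. Morrey's theorem \cite{Mo} then gives analyticity.

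Let $\chi=\DD^*(\alpha,\varphi)$. Applying $\DD^*$ to the second equation
gives $\DD^*\DD\chi=0$. Therefore
\[
\tfrac12\Delta_{\hat g}|\chi|^2=|d_A\chi|^2+|\chi\Phi|^2\ge0 .
\]
Since $\chi\to0$ at infinity, $\chi=0$. Thus \eqref{M} holds.

The stress-energy tensor is now divergence free, that is, $\beta_gS=0$. Let
$\omega=\beta_{g_0}h=O(r^{-7/4})$. We apply $\beta_g$ to the first equation
and use \eqref{bianchi} to get $\nabla^*\nabla\omega=\Ric_g\omega$. The decay
of $\omega$ permits an integration by parts, so
\[
\int|\nabla\omega|^2=\int\Ric_g(\omega,\omega)
\le c\,\|u\|_X\int r^{-2}|\omega|^2 .
\]
On the other hand, $\Delta\log r=r^{-2}$ and $|d\log r|\le1/r$ imply Hardy's
inequality $\int r^{-2}\psi^2\le4\int|d\psi|^2$ for $g_0$. It holds for $g$
with a slightly larger constant. Taking $\psi=|\omega|$ shows that $\omega=0$
when $u$ is small. This is \eqref{E}.
\end{proof}

\section{The problem at $G=0$}

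We can now state our result.

\begin{thm}\label{main}
Assume {\rm(H1)--(H3)}. Let $k\ge3$, and let $(\Gamma,Z)$ be admissible. There
exist $G_0,s_0>0$ and smooth maps $u(s,G)\in X$, $\ell(s,G)>0$, with
$u(0,0)=0$ and $\ell(0,0)=\ell_0$, such that the following hold for $0<G<G_0$
and $0<s<s_0$.
\begin{itemize}
\item[(a)] Through Lemma~\ref{wick}, the fields $(\hat g,A,\Phi)$ define an
analytic static solution of \eqref{E}--\eqref{M} with magnetic charge $k$. It
is asymptotically flat of order $3/4$. It has a bifurcate Killing horizon with
spherical sections and surface gravity $1/(4\ell)$. The group $\Gamma$ acts on
it by isometries.
\item[(b)] As $(s,G)\to(0,0)$, its scalar curvature satisfies
\[
\frac{\Scal}{8\pi G\,s^2}\longrightarrow
\frac{U_0(r)^2}{\ell_0^2\,r^2}\,|w|^2_{S^2}
\qquad\text{in }C^1_{loc}(\MM).
\]
\item[(c)] Every Killing field of the exterior $\R\times\Sigma$ is a constant
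multiple of $\partial_t$.
\end{itemize}
\end{thm}

The proof ends in Section 6. In the rest of this section we study the
linearization $\Lambda_\ell=D_u\NN(0,\ell,0)$. All operators now refer to
$g_0$ and $A_0$.

Since $D\Phi_0=0$, the terms coupling $\alpha$ to $\varphi$ in the
linearization of $\EE$ cancel against those of $\DD\DD^*$. We find
\begin{equation}\label{lin}
\Lambda_\ell(h,a,m)=\Big(\tfrac12\Delta_Lh,\quad\nabla^*\nabla a+Jh,\quad
(\nabla^*\nabla+2\FF+\ell^2M)\,m\Big).
\end{equation}
The bounded operator $J$ comes from varying the metric in $d_A^*F$. The
endomorphism $\FF$ comes from the curvature of $A_0$. It acts only on the
components of $W$ tangent to $S^2$, as $-k/r^2$ on $(1,0)$-forms and as
$k/r^2$ on $(0,1)$-forms. By the Weitzenb\"ock formula, the operator acting on
$W$ is $P+\ell^2$, where
\[
P=\nabla^*\nabla+2\FF=d_{A_0}^*d_{A_0}+d_{A_0}d_{A_0}^*+\FF .
\]

\begin{lem}\label{iso}
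The operators $\nabla^*\nabla:C^2_{3/4}\to C^0_{11/4}$ and
$\nabla^*\nabla+\ell_0^2M:E^2\to E^0$ are isomorphisms. Consequently
$\Lambda_{\ell_0}:X\to Y$ is Fredholm of index zero.
\end{lem}

\begin{proof}
Solve the Dirichlet problem on $\{r\le R\}$. Kato's inequality and the first
two barriers in \eqref{barriers} bound the solution by a multiple of
$r^{-3/4}$, or of $e^{-\eta r}$, uniformly in $R$. Let $R\to\infty$ and apply
Schauder estimates in the balls which define the norms. The maximum principle
gives uniqueness, and hence invariance, of the solution. The curvature term in
$\Delta_L$ is $O(r^{-3})$ and $\FF=O(r^{-2})$, so they are compact
perturbations. Finally, \eqref{lin} is triangular.
\end{proof}

\head{Rigidity of the metric.}
We use the following classical facts about static perturbations of the
Schwarzschild metric of mass one \cite{RWh}; see also \cite{MP,Hi}. Let $Y$ be
a spherical harmonic of degree $j\ge2$. A perturbation of this type which is
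even in $\tau$ can be brought to the Regge--Wheeler form
\begin{equation}\label{RW}
Y\big(-fH_0\,d\tau^2+f^{-1}H_2\,dr^2+r^2K\,d\Omega^2\big)
+2H_3\,dr\,({*}_{S^2}dY)
\end{equation}
by subtracting a Lie derivative $\Lie_\xi g_0$. The linearized vacuum
equations then give $H_3=0$, $H_0=H_2=:H$, and
\begin{equation}\label{RWeq}
\big((z^2-1)H_z\big)_z=\Big(j(j+1)+\frac4{z^2-1}\Big)H,\qquad
K'=H'+\frac{2H}{r^2f},
\end{equation}
where $z=r-1$.

The field $\xi$ is given by a local formula. Write the mixed part of the
perturbation as $2(p\,dY+p'\,{*}dY)$, with one-forms $p,p'$ on $\R^2$. Write
its trace-free part on $S^2$ as that of
$r^2\delta^*_{S^2}(b\,dY+b'\,{*}dY)$, with functions $b,b'$ on $\R^2$. Then
\begin{equation}\label{xi}
\xi^\flat=Y\big(p-\tfrac12r^2db\big)+\tfrac12r^2\big(b\,dY+b'\,{*}dY\big).
\end{equation}

\begin{prop}\label{rigid}
If $h\in C^2_{3/4}$ and $\Delta_Lh=0$, then $h=0$.
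\end{prop}

\begin{proof}
By rescaled elliptic estimates, $\nabla^nh=O(r^{-3/4-n})$ for all $n$. From
\eqref{bianchi} we have $\nabla^*\nabla\beta_{g_0}h=0$, so $\beta_{g_0}h=0$ by
the maximum principle. Hence $D\Ric_{g_0}(h)=0$.

The projections on the isotypic components for $SO(3)$ preserve these
properties. So we may assume that $h$ has a fixed degree $j$. The component
$j=1$ vanishes, since $\Gamma_0$ fixes no vector. In the other cases we show
that $h=\Lie_\xi g_0$, where $\xi$ is smooth on $\MM$, is invariant under
$O(2)\times\Gamma_0$, and satisfies $\nabla^n\xi=O(r^{1/4-n})$.

Suppose $j\ge2$. The sum of the fields \eqref{xi}, over a basis of harmonics,
has the required smoothness, invariance and growth. The remainder \eqref{RW}
is therefore smooth on $\MM$ and tends to zero at infinity. In particular $H$
is bounded at $z=1$. The indicial roots of \eqref{RWeq} there are $\pm1$, so
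$H$ vanishes at $z=1$. The maximum principle gives $H=0$. Then $K$ is
constant, hence zero.

Suppose $j=0$, and let $r^2K\,d\Omega^2$ be the angular part of $h$. Put
$\xi=\zeta\,\partial_r$ with $\zeta=rK/2$. By the linearized Birkhoff theorem,
on $r>2$ the tensor $h-\Lie_\xi g_0$ is the sum of a change of mass $c_1$ and
a rescaling $c_2f\,d\tau^2$ of $\tau$. Decay forces $c_2=0$. With
$q=\zeta f'-2c_1/r$ we then have
\[
f^{-1}h_{\tau\tau}=q/f,\qquad fh_{rr}=2\zeta'-q/f .
\]
Since $h$ is smooth on the axis, these two quantities have the same finite
limit at $r=2$. Finiteness gives $q(2)=0$, that is, $\zeta(2)=2c_1$. Equality
gives $q'(2)=\zeta'(2)f'(2)$, that is, $\zeta(2)=c_1$. So $c_1=\zeta(2)=0$,
and $\xi=(\zeta/f)\nabla r$ is smooth on $\MM$.

In both cases $\beta_{g_0}h=0$ now gives $\nabla^*\nabla\xi=0$. The field
$\xi$ has no $\tau$ component. For large $r$ regard it as a vector field on
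$\R^3$. Its Cartesian components satisfy
\[
\Delta_{\R^3}\xi^i
=O\big(r^{-1}|\partial^2\xi|+r^{-2}|\partial\xi|+r^{-3}|\xi|\big)
=O(r^{-11/4}).
\]
Subtracting a Newtonian potential of size $O(r^{-3/4})$ leaves a harmonic
function of sublinear growth outside a ball. Hence $\xi$ tends to a constant
vector. This vector is fixed by $\Gamma_0$, so it is zero. The maximum
principle gives $\xi=0$.
\end{proof}

\head{The degenerate family.}
In the next statement we do not impose invariance under $\hat\Gamma$.

\begin{prop}\label{kernel}
Let $k\ge3$. The $O(2)$-invariant solutions of $(P+\ell_0^2)W=0$ with finite
$E^2$ norm are exactly the forms $U_0\,\tilde w$ with $\tilde w\in\HH$.
\end{prop}

\begin{proof}
We write $W=\rho\,e^r+w^++w^-$, where $e^r=f^{-1/2}dr$ and $w^+$, $w^-$ are of
type $(1,0)$, $(0,1)$ on $S^2$. On the homogeneous line bundle of degree
$2n\ge0$ over the unit sphere, the connection Laplacian has the eigenvalues
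$j(j+1)-n^2$, $j=n,n+1,\dots$, each eigenspace being irreducible of degree $j$
\cite{WY}. For $w^+$, $\rho$ and $w^-$ we have $n=k-1$, $k$ and $k+1$. Since
$P$ commutes with $SO(3)$, we may treat $j=k-1$ and $j\ge k$ separately.

The forms with $j=k-1$ are sums of terms $U(r)\tilde w$ with $\tilde w\in\HH$.
Such a form is coclosed, and its exterior derivative is $dU\wedge\tilde w$.
Therefore
\[
P(U\tilde w)=\big(-(fU')'-kr^{-2}U\big)\tilde w,
\]
and the assertion for $j=k-1$ follows from \eqref{radial}.

Now let $W\ne0$ contain only degrees $j\ge k$. Denote by $\|\cdot\|$ the $L^2$
norm on a sphere $\{r=\mathrm{const}\}$, taken with the pointwise norm of
$g_0$ and the area form of the unit sphere. Put $U(r)=r\|W\|$. The volume form
is $r^2\,d\tau\,dr\,d\Omega$, and we omit the factor $8\pi$ coming from
$\tau$. We discard the derivative of $W$ in the $\tau$ direction. The radial
derivative contributes at least
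\[
\int_2^\infty f\,r^2\big((U/r)'\big)^2dr
=\int_2^\infty\Big(fU'^2+\frac{f'}r\,U^2\Big)dr .
\]

The derivative of $W$ along the sphere is the sum of two terms. The first is
$r^{-1}$ times the intrinsic derivative of $(\rho,w^+,w^-)$ on the unit
sphere. The second comes from the second fundamental form, and its squared
norm is $fr^{-2}(2|\rho|^2+|w^+|^2+|w^-|^2)$. For $j\ge k$ the intrinsic
eigenvalues are at least $3k-1$ on $w^+$ and at least $k$ on $\rho$. We use
$|x+y|^2\ge\frac12|x|^2-|y|^2$. The angular derivatives and $2\FF$ together
then contribute at least $\int_2^\infty I\,dr$, where
\[
I=\Big(\frac{3k-1}2-f-2k\Big)\|w^+\|^2+\Big(\frac k2-2f\Big)\|\rho\|^2
+(2k-f)\|w^-\|^2 .
\]
Each of the three coefficients exceeds $f-k-1$. For the first this says
$(k+1)/2>2f$, which holds because $k\ge3$ and $f<1$; the other two are
immediate. Since $rf'+f=1$, we conclude that
\[
\langle PW,W\rangle>\int_2^\infty\Big(fU'^2-\frac k{r^2}U^2\Big)dr
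\ge-\ell_0^2\int_2^\infty U^2dr=-\ell_0^2\langle W,W\rangle .
\]
So $W$ is not a solution.
\end{proof}

\section{Degenerate perturbation theory}

Let $X'\subset X$ and $Y'\subset Y$ be the subspaces on which the $W$
component is $L^2$-orthogonal to $W_0$. Let $\Pi:Y\to Y'$ be the projection
along $W_0$.

\begin{lem}\label{LS}
There is a smooth map $y(s,\ell,G)\in X'$, defined near $(0,\ell_0,0)$, such
that
\[
\Pi\,\NN\big(sW_0+y(s,\ell,G),\ell,G\big)=0 .
\]
It is the only small solution of this equation in $X'$, and:
\begin{itemize}
\item[(i)] $y(0,\ell,0)=0$ and $\partial_sy(0,\ell,0)=0$;
\item[(ii)] the massive part of $y(0,\ell,G)$ is zero.
\end{itemize}
\end{lem}

\begin{proof}
Suppose $\Lambda_{\ell_0}(h,a,m)=0$. Then $h=0$ by Proposition~\ref{rigid}. By
Lemma~\ref{iso}, $a$ and all massive components other than $W$ vanish.
Proposition~\ref{kernel} and Lemma~\ref{fixed} give $W\in\R W_0$. Thus the
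kernel of $\Lambda_{\ell_0}$ is $\R W_0$.

Since $P$ is symmetric, the range lies in $Y'$. Since the index is zero,
$\Lambda_{\ell_0}:X'\to Y'$ is an isomorphism. The implicit function theorem
gives $y$ and its uniqueness.

Property (i) follows from $\NN(0,\ell,0)=0$ and
\begin{equation}\label{cross}
\Lambda_\ell W_0=(\ell^2-\ell_0^2)W_0 .
\end{equation}
For (ii), note that by \eqref{trunc} the map $\NN$ sends the subspace
$\{m=0\}$ of $X'$ into the corresponding subspace of $Y'$. The operator
$\Lambda_{\ell_0}$ is an isomorphism between these subspaces. We apply the
implicit function theorem in them and use uniqueness.
\end{proof}

The equation $\NN=0$ is now reduced to the scalar equation
\begin{equation}\label{reduced}
B(s,\ell,G):=\big\langle\NN(sW_0+y(s,\ell,G),\ell,G),\,W_0\big\rangle=0 .
\end{equation}

\section{Vortex lattice black holes}

\noindent{\it Proof of Theorem~\ref{main}.}

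\head{Step 1:} Solution of the reduced equation.

By Lemma~\ref{LS}(ii) and \eqref{trunc}, $B(0,\ell,G)=0$. Hence $B=s\tilde B$
with $\tilde B$ smooth. By Lemma~\ref{LS}(i) and \eqref{cross},
\[
\tilde B(0,\ell,0)=(\ell^2-\ell_0^2)\langle W_0,W_0\rangle .
\]
The implicit function theorem gives a smooth function $\ell(s,G)$, with
$\ell(0,0)=\ell_0$, along which $\tilde B=0$. Set
\[
u(s,G)=sW_0+y(s,\ell(s,G),G).
\]
Then $\NN=0$. For small $(s,G)$, Theorem~\ref{gauge} and Lemma~\ref{wick} give
an analytic static solution with a bifurcate horizon.

The definition of $X$ shows that $h=O(r^{-3/4})$, with the corresponding decay
of two derivatives, and that $\Phi\to\Phi_0$ exponentially. The lapse tends to
$\ell$, so the surface gravity for the normalized time $\ell t$ is
$1/(4\ell)$. The form $da$ has no flux through spheres and $\alpha'$ decays
exponentially, so the magnetic charge is that of $A_0$. The tensor $h$ is
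$\Gamma$-invariant. This proves (a).

\head{Step 2:} The curvature at second order.

By Lemma~\ref{LS}(ii), the massive part $m(s,G)$ of $u(s,G)$ vanishes at
$s=0$. So $m/s$ extends continuously to $s=0$. By Lemma~\ref{LS}(i),
\[
m(s,G)/s\to W_0\quad\text{in }E^2\quad\text{as }(s,G)\to(0,0).
\]
In particular $\varphi/s\to0$. Since $Q\Phi_0=0$, we have
\[
D\Phi=\alpha'\Phi_0+d_{A_0}\varphi+\alpha\varphi .
\]
Therefore $D\Phi/s\to W_0\Phi_0$ in $C^1_{loc}$. Also $V(\Phi)/s^2\to0$ in
$C^1_{loc}$, because $V$ vanishes to second order at $\Phi_0$. The trace of
\eqref{E} is
\[
\Scal=8\pi G\big(|D\Phi|_{\hat g}^2+4V(\Phi)\big).
\]
As $|W_0\Phi_0|^2_{g_0}=|W_0|_{g_0}^2=U_0^2r^{-2}|w|^2_{S^2}$, this proves (b).

\head{Step 3:} Killing fields.

Let $\gamma$ be the metric of the slice $\Sigma$. We claim that, for small
$s,G>0$, no nonzero Killing field $\Xi$ of $\gamma$ satisfies $\Xi(\Scal)=0$.
Here $\Scal$ is still the scalar curvature of the spacetime.

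Suppose not. Then there are such fields $\Xi_n$ along a sequence
$(s_n,G_n)\to(0,0)$. The slice metrics converge in $C^2_{loc}$ to
$\ell_0^2\gamma_0$, where $\gamma_0=f^{-1}dr^2+r^2d\Omega^2$. Normalize
$|\Xi_n|+|\nabla\Xi_n|=1$ at a fixed point. Along any curve, the pair
$(\Xi_n,\nabla\Xi_n)$ solves a linear differential equation whose coefficients
are given by the connection and the curvature. So a subsequence converges in
$C^1_{loc}$ to a nonzero Killing field $\Xi$ of $\gamma_0$.

This field preserves $|\Ric_{\gamma_0}|^2=6r^{-6}$, so it is tangent to the
spheres. It then commutes with their unit normal, and is therefore an
infinitesimal rotation independent of $r$. Dividing $\Xi_n(\Scal)=0$ by
$8\pi G_ns_n^2$ and using (b), we obtain $\Xi(|w|^2_{S^2})=0$. The flow of
$\Xi$ thus preserves the finite zero set of $w$, which must lie on the axis of
rotation. This contradicts condition (iii) in the definition of an admissible
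pair, and proves the claim.

Finally, let $\psi\,\partial_t+\Xi_t$ be a Killing field of $-N^2dt^2+\gamma$,
where $\psi$ is a function and $\Xi_t$ is tangent to $\Sigma$. The spatial
components of Killing's equation say that each $\Xi_t$ is a Killing field of
$\gamma$. The scalar curvature is independent of $t$ and is preserved by
Killing fields, so $\Xi_t(\Scal)=0$. By the claim, $\Xi_t=0$. The remaining
components of Killing's equation give $d\psi=0$. This proves (c). \qed

\section{Conclusions}

In both the Georgi--Glashow and the Weinberg--Salam model with weak gravity,
and in every magnetic charge $k\ge3$, there are static black holes which have
no continuous spatial symmetry. They arise where the $W$ field first becomes
unstable around an abelian magnetic black hole. At that point all arrangements
of $2k-2$ vortices solve the linear problem, and every admissible arrangement
continues to an exact solution of the full equations.

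The result is perturbative, and the constants $G_0$ and $s_0$ depend on the
model and on $k$. We have not shown that $G_0$ exceeds the physical value of
the coupling for a given charge. Nor do we determine which arrangement has
least energy, or whether any of these solutions is dynamically stable. The
finite group $\Gamma$ was used twice: to make the reduced equation scalar, and
to remove the translations of the black hole. To construct solutions with no
spatial isometry at all, one would have to study the reduced problem on the
whole of $\HH$.

\end{document}
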